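\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\R}{{\bf R}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cT}{{\cal T}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corol}[Theorem]{Corollary}

\begin{document}

\title{Resolvent estimates for several convex transparent obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} We consider the transmission problem for disjoint convex bodies in which waves travel faster than outside. For two bodies, in any dimension, we prove that the cutoff resolvent obeys the non-trapping bound. This settles a conjecture of Cardoso and Vodev in a stronger form. For $N$ bodies in the plane with refraction indices $q_j<1$, we show that the bound holds for all shapes and positions if and only if $\sum\arccos q_j<\pi$. Above this threshold we construct strictly convex bodies whose resolvent is not polynomially bounded in any strip, so the conjecture does not extend to three bodies. We also deduce uniform boundary stabilization.

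\section{Introduction and statement of results}

Let $\cO_1,...,\cO_N\subset\R^n$, $n\ge 2$, be bounded convex domains with smooth boundaries $\Gamma_j$ and pairwise disjoint closures. Strict convexity, by which we mean positive curvature, is assumed only where stated. Put $\cO=\cup\cO_j$, $\Gamma=\cup\Gamma_j$, and let $\nu$ be the unit normal pointing out of $\cO$. Our subject is the high frequency behavior of the problem
\begin{equation}\label{pb}
\left\{
\begin{array}{l}
(\Delta+\lambda^2q_j^2)u_j=f_j\quad\mbox{in}\quad\cO_j,\ j=1,...,N,\\
(\Delta+\lambda^2)u_0=f_0\quad\mbox{in}\quad\R^n\setminus\overline{\cO},\\
u_j=u_0,\ \partial_\nu u_j=\partial_\nu u_0\quad\mbox{on}\quad\Gamma_j,\ j=1,...,N,\\
u_0\ \mbox{outgoing},
\end{array}
\right.
\end{equation}
where the refraction indices are constants with $0<q_j<1$. Thus the speed $1/q_j$ in $\cO_j$ exceeds the exterior speed. Set
$$\alpha_j=\arccos q_j\in(0,\pi/2).$$
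An exterior ray making an angle less than $\alpha_j$ with $\Gamma_j$ is totally reflected.

Let $q=q_j$ in $\cO_j$ and $q=1$ elsewhere. Then (\ref{pb}) is the equation $(\Delta+\lambda^2q^2)u=f$ for an outgoing $u\in H^2_{loc}(\R^n)$. The resolvent $R(\lambda)=(\Delta+\lambda^2q^2)^{-1}:L^2_{comp}\to H^2_{loc}$ continues meromorphically from $\im\lambda>0$ across $\R\setminus\{0\}$, where it has no poles. We study two properties, each required for all $\chi\in C_0^\infty(\R^n)$. The first is the non-trapping bound
\begin{equation}\label{NT}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C|\lambda|^{-1},\quad\lambda\in\R,\ |\lambda|\ge 1.
\end{equation}
The second is that, for some $C,C_1,C_2>0$ and some $p$, the cutoff resolvent is analytic and satisfies
\begin{equation}\label{ST}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C|\lambda|^{p}\quad\mbox{in}\quad|\im\lambda|\le C_1,\ |\re\lambda|\ge C_2.
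\end{equation}
By \cite[Lemma 2.3]{V}, (\ref{NT}) implies (\ref{ST}) with $p=-1$. If $R_0(\lambda)=(\Delta+\lambda^2)^{-1}$ is the free resolvent, then
\begin{equation}\label{res}
R=R_0+\lambda^2R(1-q^2)R_0=R_0+\lambda^2R_0(1-q^2)R.
\end{equation}
Hence (\ref{ST}) holds for all $\chi$ once it holds for one $\chi$ equal to $1$ on $\cO$.

For one strictly convex body, (\ref{NT}) is due to Cardoso, Popov and Vodev \cite{CPV}; see \cite{Gal} for the location of the resonances. If the index is larger than $1$, even (\ref{ST}) fails \cite{PV}. Moiola and Spence \cite{MS} proved (\ref{NT}) for one star-shaped body. The extensions to rough coefficients in \cite{GPS}, \cite{EIMO} also rest on a monotonicity condition with respect to a single center, which two disjoint bodies never satisfy. For two impenetrable strictly convex bodies, the trapped ray between them destroys (\ref{NT}), while (\ref{ST}) holds by the work of Ikawa \cite{I1} and G\'erard \cite{G}. Cardoso and Vodev \cite[Section 1]{CV} conjectured that (\ref{ST}) also holds for two strictly convex transparent bodies. We prove more.

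\begin{Theorem}\label{T1} Let $N=2$ and $n\ge 2$. Then (\ref{NT}) holds for all $q_1,q_2\in(0,1)$. In particular, the conjecture of \cite{CV} is true, with $p=-1$ and without strict convexity.
\end{Theorem}

The order $|\lambda|^{-1}$ is that of the free resolvent, and it is valid even when the bodies have parallel flat faces. Following single rays is not enough to prove it. Rays split at $\Gamma$, and two rays arriving at the same point may interfere and send all their energy into one outgoing branch (see \cite{Mi}, \cite{Ga}).

With three or more bodies, a ray may be trapped by total reflections alone. In the plane we determine exactly which indices rule out a loss in the resolvent estimate.

\begin{Theorem}\label{T2} Let $n=2$ and fix $q_1,...,q_N\in(0,1)$. The bound (\ref{NT}) holds for every choice of $\cO_1,...,\cO_N$ if and only if
\begin{equation}\label{thr}
\alpha_1+...+\alpha_N<\pi.
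\end{equation}
\end{Theorem}

For $N\ge 2$ equal indices, (\ref{thr}) reads $q_j>\cos(\pi/N)$. For instance, it holds for three bodies whose speeds are less than twice the exterior speed. The relative position of the bodies is arbitrary.

Above the threshold one might still expect (\ref{ST}). Recall the no-eclipse condition: no $\overline\cO_j$ meets the closed convex hull of two other bodies. For strictly convex Dirichlet obstacles satisfying it, (\ref{ST}) was proved by Ikawa \cite{I2} under an additional dynamical hypothesis, and by Vacossin \cite{Va} in the plane with no further hypothesis. The analogue for transparent bodies is false.

\begin{Theorem}\label{T3} Let $n=2$ and $\alpha_1+...+\alpha_N>\pi$. Then there are strictly convex bodies $\cO_1,...,\cO_N$, satisfying the no-eclipse condition, for which (\ref{ST}) fails whatever the constants $C,C_1,C_2,p$.
\end{Theorem}

In these examples every strip contains either infinitely many resonances or a sequence along which the resolvent grows faster than any power. Our proof does not decide which. We also leave open the threshold for $N\ge 3$ bodies in dimension $n\ge 3$.

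The conjecture was motivated by boundary stabilization. Let $\cO\Subset\Omega_1\Subset...\Subset\Omega_{m+1}=\Omega$, $m\ge 0$, where the $\Omega_k$ are bounded, smooth and convex. Let $\widetilde q=q$ in $\Omega_1$ and $\widetilde q=\widetilde q_k$ in $\Omega_{k+1}\setminus\Omega_k$, with constants $1<\widetilde q_1<...<\widetilde q_m$. Given a smooth function $a>0$ on $\partial\Omega$, consider
\begin{equation}\label{wave}
\left\{
\begin{array}{l}
(\widetilde q^{\,2}\partial_t^2-\Delta)u=0\quad\mbox{in}\quad\Omega\times(0,+\infty),\\
\partial_\nu u+a\partial_tu=0\quad\mbox{on}\quad\partial\Omega\times(0,+\infty).
\end{array}
\right.
\end{equation}
Its energy is $E(t)=\int_\Omega(|\nabla u|^2+\widetilde q^{\,2}|\partial_tu|^2)dx$.

\begin{corol}\label{C} Assume that $N=2$, or that $n=2$ and (\ref{thr}) holds. Then there are $C,\gamma>0$ such that $E(t)\le Ce^{-\gamma t}E(0)$ for all finite energy solutions of (\ref{wave}).
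\end{corol}

By the results of \cite{CV}, the conjectured bound (\ref{ST}) would have given subexponential decay with a loss of derivatives, for strictly convex $\Omega_k$.

We argue by contradiction with semiclassical measures, as Burq did in \cite{B}; such measures at an interface were studied by Miller \cite{Mi}. The main point is that the force exerted by $\Gamma$ on a wave always points along $\nu$, whatever the interference. This is a form of the Rellich--Morawetz identity used in \cite{MS}. For two bodies we test it with a vector field that degenerates along their common normal; related fields appear in \cite{CSGS}, \cite{La}. In the plane we use it to show that the convex hull of the support of the measure is a polygon, whose angles we then estimate. Theorem \ref{T3} uses Gaussian beams (see \cite{R}, \cite{MZ}) that stay for a long time near a hyperbolic ray and return to it after a bounded loss. A similar mechanism for the damped wave equation was found by Burq and Christianson \cite{BC}.

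Section 2 contains the general properties of the measures and the proof of Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in Sections 3 and 4, and Corollary \ref{C} in Section 5.

\section{The case of two bodies}

Except in the proof of Theorem \ref{T1}, $N$ is arbitrary in this section. Put $P=h^2\Delta+q^2$. By a {\it quasimode} we mean a sequence $u_h\in H^2(\R^n)$, $h\to 0^+$, supported in a fixed compact set, such that
$$\|u_h\|_{L^2}=1,\qquad\|Pu_h\|_{L^2}=o(h).$$

\begin{prop}\label{qm} The bound (\ref{NT}) holds if and only if there is no quasimode.
\end{prop}

A quasimode is bounded in the semiclassical space $H^2$. Along a subsequence it therefore has a semiclassical measure $\mu$, which is a probability measure on $T^*\R^n$ with $\int|\xi|^4d\mu<\infty$ (see \cite[Chapter 5]{Z}). The $H^2$ bound allows us to insert frequency cutoffs. So the convergence $\langle{\rm Op}_h(a)u_h,u_h\rangle\to\int a\,d\mu$ holds for all the operators of order at most two used below.

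Over $\R^n\setminus\Gamma$, the measure $\mu$ is carried by $|\xi|=q(x)$ and is invariant under the flow of $\xi\cdot\partial_x$. Since $\re\langle Pu_h,\varphi u_h\rangle\to 0$, we have $\int\varphi|\xi|^2d\mu\ge(\min q^2)\int\varphi\,d\mu$ for smooth $\varphi(x)\ge 0$. Consequently,
\begin{equation}\label{nz}
\mbox{if $\xi=0$ $\mu$-a.e. over a Borel set $E\subset\R^n$, then $\mu(E\times\R^n)=0$.}
\end{equation}
Let $\Sigma$ be the support of the projection of $\mu$ to $\R^n_x$. It is compact and nonempty.

\begin{lemma}\label{force} There is a finite measure $\varpi\ge 0$ on $\Gamma\cap\Sigma$ such that, for every smooth real vector field $Z$,
\begin{equation}\label{vir}
2\int(DZ(x)\xi)\cdot\xi\,d\mu+\int_\Gamma Z\cdot\nu\,d\varpi=0.
\end{equation}
Moreover, $\xi\cdot\nu=0$ $\mu$-a.e. over $\Gamma$.
\end{lemma}

\begin{lemma}\label{face} For every unit vector $\omega$, the maximum of $\omega\cdot x$ on $\Sigma$ is attained at some point $x\in\Sigma\cap\Gamma$ with $\omega\cdot\nu(x)\le 0$.
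\end{lemma}

Near $x_0\in\Gamma_j$ we use normal geodesic coordinates $(s,y)\in\R^{n-1}\times\R$ centered at $x_0$, with $y<0$ in $\cO_j$, and dual variables $(\sigma,\eta)$. We choose them so that $|\xi|^2=\eta^2+g(s,y)\sigma\cdot\sigma$ with $g(0,0)=I$. The next lemma says that a wave close enough to normal incidence cannot be totally reflected.

\begin{lemma}\label{trans} Let $0<\sigma_0<\sigma_1<q_j$. Suppose that $\mu$ vanishes on $\{x\in U\cap\cO_j,\,|\sigma|<\sigma_1\}$ for a neighborhood $U$ of $x_0$. Then $\mu$ vanishes on $\{x\in U',\,|\sigma|\le\sigma_0\}$ for some neighborhood $U'$ of $x_0$ in $\R^n$.
\end{lemma}

We first deduce the theorem from these four statements.\\

{\it Proof of Theorem \ref{T1}.} Suppose there is a quasimode. Choose Euclidean coordinates $x=(x_1,x')$ in which $p_1=-de_1\in\Gamma_1$ and $p_2=de_1\in\Gamma_2$, $d>0$, realize the distance between the bodies. By convexity,
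$$\cO_1\subset\{x_1<-d\},\qquad\cO_2\subset\{x_1>d\},\qquad(x-p_j)\cdot\nu\ge 0\ \mbox{on}\ \Gamma_j.$$
Given $\varepsilon>0$, there is a smooth function $\psi$ with $\psi(t)=t\mp d$ for $\pm t\ge d$ and $\psi'\ge-\varepsilon$ on $[-d,d]$. The field $Z=(\psi(x_1),x')$ equals $x-p_j$ on $\Gamma_j$, so (\ref{vir}) gives
$$\int|\xi'|^2d\mu+\int_{|x_1|\ge d}\xi_1^2\,d\mu\le\varepsilon\int\xi_1^2\,d\mu.$$
Let $\varepsilon\to 0$ and use (\ref{nz}). We find that $\mu$ is carried by $\{|x_1|<d,\ \xi=\pm e_1\}$. In particular it vanishes over $\cO$.

By Lemma \ref{face} there is a point $x_0\in\Sigma\cap\Gamma$. It lies on one of the planes $x_1=\pm d$, so $\nu(x_0)=\mp e_1$. For any $\sigma_0>0$ we thus have $|\sigma|\le\sigma_0$ $\mu$-a.e. over a neighborhood of $x_0$. Lemma \ref{trans} now gives $x_0\notin\Sigma$, a contradiction.
\eproof

{\it Proof of Proposition \ref{qm}.} By analytic continuation,
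\begin{equation}\label{left}
u=R(\lambda)(\Delta+\lambda^2q^2)u,\quad u\in H^2_{comp}.
\end{equation}
Hence a quasimode contradicts (\ref{NT}).

Conversely, suppose that (\ref{NT}) fails. By complex conjugation it fails for $\lambda\to+\infty$. So there are a ball $B_\rho\Supset\cO$, a sequence $\lambda=1/h\to+\infty$, and $f_h$ supported in $B_\rho$, such that $\|f_h\|=o(\lambda)$ and $v_h=R(\lambda)f_h$ has norm $1$ in $L^2(B_{2\rho})$. If $\chi_0\in C_0^\infty(B_{2\rho})$ equals $1$ on $B_\rho$, then
$$(1-\chi_0)v_h=-R_0(\lambda)[\Delta,\chi_0]v_h.$$
The free resolvent estimate and elliptic regularity show that $v_h$ is bounded in the semiclassical $H^2_{loc}$. Let $\mu_0$ be a semiclassical measure of $v_h$. Since $R_0$ is outgoing, over $|x|>2\rho$ this measure is carried by rays issued from $B_{2\rho}$ (see \cite{B}). On these rays $x\cdot\xi>0$.

For real $\psi\in C_0^\infty$, the limit $h^{-1}\im\langle Pv_h,\psi v_h\rangle\to 0$ gives $\int\xi\cdot\nabla\psi\,d\mu_0=0$. Take $\psi$ radial, nonincreasing and equal to $1$ on $B_{3\rho}$. It follows that $\mu_0=0$ over $|x|>3\rho$, so $v_h$ and $h\nabla v_h$ tend to $0$ in $L^2_{loc}$ there. Cutting $v_h$ off in that region and normalizing gives a quasimode.
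\eproof

{\it Proof of Lemma \ref{force}.} We have $\re\langle Pu_h,2Z\cdot\nabla u_h+({\rm div}Z)u_h\rangle\to 0$. Integration by parts turns this into
\begin{equation}\label{rel}
2\re\int(DZ\,h\nabla u_h)\cdot h\nabla\overline u_h\,dx+\int_\Gamma[q^2]\,Z\cdot\nu\,|u_h|^2dS\to 0,
\end{equation}
where $[q^2]>0$ is the jump of $q^2$ in the direction $\nu$. Taking $Z=\nu$ on $\Gamma$ shows that the measures $[q^2]|u_h|^2dS$ are bounded. Any weak limit $\varpi$ satisfies (\ref{vir}). Fields $\varphi\nabla y$, with $\varphi$ supported outside $\Sigma$, show that $\varpi$ is carried by $\Sigma$.

Finally, take $Z=\varepsilon\phi(y/\varepsilon)\nabla y$, where $\phi\in C_0^\infty(\R)$, $\phi(0)=0$, $\phi'(0)=1$. Then $Z=0$ on $\Gamma$, and $DZ\to 1_\Gamma\,\nu\otimes\nu$ pointwise and boundedly as $\varepsilon\to 0$. Thus $\int_{x\in\Gamma}(\xi\cdot\nu)^2d\mu=0$.
\eproof

{\it Proof of Lemma \ref{face}.} Let $\Sigma_\omega$ be the set of maximum points, and fix $x_0\in\Sigma_\omega$. If the assertion is false, then $\omega\cdot\nu\ge c>0$ on $U\cap\Gamma$ for some neighborhood $U$ of $\Sigma_\omega$. Fix $\delta>0$ small. For all unit vectors $\omega'$ close enough to $\omega$, the set $\Sigma\cap\{\omega'\cdot(x-x_0)\ge-\delta\}$ lies in $U$. Let $\phi$ be smooth, with $\phi=0$ on $(-\infty,-\delta]$ and $\phi'>0$ on $(-\delta,+\infty)$, and put
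\begin{equation}\label{cap}
Z(x)=\phi(\omega'\cdot(x-x_0))\,\omega'.
\end{equation}
Both integrands in (\ref{vir}) are nonnegative on the supports of the measures. Hence $\omega'\cdot\xi=0$ $\mu$-a.e. over $|x-x_0|<\delta$. Using $n$ independent vectors $\omega'$ and (\ref{nz}), we get $x_0\notin\Sigma$, which is absurd.
\eproof

{\it Proof of Lemma \ref{trans}.} Shrink $U$ and extend $g$ from $U$ to $\R^n$, equal to $I$ outside a compact set, so that $\sigma_1^2\sup\|g\|<q_j^2$. In $U$ the operator $P$ differs from
$$P_0=h^2\partial_y^2+h^2{\rm div}_s\,g\nabla_s+q(y)^2$$
by $h^2$ times a first order differential operator. Let $\varphi\in C_0^\infty(U)$ equal $1$ near $x_0$, and let $b\in C_0^\infty(|\sigma|<\sigma_1)$ equal $1$ near $|\sigma|\le\sigma_0$. Put $v=b(hD_s)\varphi u_h$. The operator $b(hD_s)\varphi$ commutes with $q$, so $\|P_0v\|_{L^2}=O(h)$.

With norms and scalar products taken in $L^2(ds)$, set for $y\neq 0$
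$$e(y)=\|h\partial_yv\|^2+q(y)^2\|v\|^2-\langle g\,h\nabla_sv,h\nabla_sv\rangle,\qquad F(y)=h^{-1}\|P_0v\|.$$
Since $\|h\nabla_sv\|\le\sigma_1\|v\|$, the function $e$ is uniformly equivalent to $\|h\partial_yv\|^2+\|v\|^2$. The latter is continuous at $y=0$, because $v\in H^2$. Moreover $\int(e+F^2)dy\le C$, and
$$|e'|=\left|2\re\langle P_0v,\partial_yv\rangle-\langle(\partial_yg)h\nabla_sv,h\nabla_sv\rangle\right|\le C(F\sqrt e+e),\quad y\neq 0.$$
Integrating from $y=\pm\infty$ gives $\sup e\le C$.

By hypothesis $\int_{y<-\varepsilon}e\,dy\to 0$ for each $\varepsilon>0$. As $e$ is bounded, $\int_{y<0}e\,dy\to 0$. The differential inequality then gives $\sup_{y<0}e\to 0$. Hence $e(+0)\to 0$, and $e(y)\le o(1)+C\sqrt y$ for $0<y<1$. Therefore
\begin{equation}\label{layer}
\mu\left(\{|y|<\varepsilon,\ \varphi=1,\ b=1\}\right)\le C\varepsilon^{3/2}.
\end{equation}
This proves the assertion over $y=0$.

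Suppose now that $(x,\xi)\in{\rm supp}\,\mu$, with $y>0$, $|\sigma|\le\sigma_0$ and $x$ close to $x_0$. Since $|\xi|=1$, the line through $(x,\xi)$ meets $\Gamma$ transversally at a nearby point, and $\varphi=b=1$ near the intervening segment. By invariance, a thin tube of lines around this segment has mass at least $c\varepsilon$ in $0<y<\varepsilon$, with $c>0$. This contradicts (\ref{layer}).
\eproof

\section{The case of several bodies in the plane}

Let $n=2$, and let $\mu$, $\Sigma$ be associated with a quasimode. Given $x_0\in\Gamma_j$ and a unit tangent $\tau$ at $x_0$, write $v(\theta)=\cos\theta\,\nu(x_0)+\sin\theta\,\tau$. We consider sectors
\begin{equation}\label{sec}
{\cal C}=\{rv(\theta):r\ge 0,\ -\theta_1\le\theta\le\theta_2\},\qquad 0\le\theta_1\le\theta_2,\quad\theta_1+\theta_2<\pi.
\end{equation}
The sufficiency of (\ref{thr}) will be derived from the following estimate.

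\begin{prop}\label{vertex} If $x_0\in\Sigma\cap\Gamma_j$ and $\Sigma\subset x_0+{\cal C}$, then $\sin\theta_1\ge q_j\sin\theta_*$, where $\theta_*=\max(\theta_2,\pi/2)$.
\end{prop}

{\it Proof of Theorem \ref{T2}.} Suppose there is a quasimode, and let $K$ be the convex hull of $\Sigma$. By Lemma \ref{face}, $K$ is not a point. If $x$ is an exposed point of $K$, that is, the only maximum point on $K$ of some function $\omega\cdot x$, the same lemma gives $x\in\Gamma$ and $\omega\cdot\nu(x)\le 0$.

Take $k\ge 2$ exposed points on one curve $\Gamma_j$. At each of them, the normal cone of their convex hull contains both $\nu(x)$ and the exposing vector $\omega$. Its opening is therefore at least $\pi/2$. These openings add up to $2\pi$, so $k\le 4$. A compact convex set is the closed convex hull of its exposed points. Hence $K$ is a polygon, possibly a segment, with vertices in $\Sigma\cap\Gamma$.

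At a vertex $x_0\in\Gamma_j$ we have $\omega\cdot\nu(x_0)\le 0$ on the whole normal cone of $K$. So the tangent cone of $K$ contains $\nu(x_0)$, and it has the form (\ref{sec}) for one of the two choices of $\tau$. The exterior angle of $K$ at $x_0$ is $\delta=\pi-\theta_1-\theta_2$.

If $\theta_2\le\pi/2$, Proposition \ref{vertex} gives $\theta_2\ge\theta_1\ge\pi/2-\alpha_j$, so $\delta\le 2\alpha_j$. If $\theta_2\ge\pi/2$, put $\beta=\pi-\theta_2\in(0,\pi/2]$. The function $\arcsin(q_j\sin\beta)$ is concave on $[0,\pi/2]$, with end values $0$ and $\pi/2-\alpha_j$. Thus the proposition gives
\begin{equation}\label{ang}
\delta\le\beta-\arcsin(q_j\sin\beta)\le 2\alpha_j\beta/\pi.
\end{equation}

We claim that the exterior angles at the vertices on $\Gamma_j$ add up to at most $2\alpha_j$. For a single vertex this has just been shown. Suppose there are $k\ge 2$ of them. Seen from any one, the others lie in ${\cal C}\cap\{v\cdot\nu\le 0\}$, by the convexity of $\cO_j$. Since $\theta_1<\pi/2$, this set is the sector $\pi/2\le\theta\le\theta_2$. So (\ref{ang}) applies at each of the $k$ vertices, and the polygon they span has interior angle at most $\pi/2-\beta$ there. Summing, we get
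$$(k-2)\pi\le k\pi/2-\sum\beta.$$
Hence $\sum\beta\le\pi$, and (\ref{ang}) proves the claim. All the exterior angles of $K$ add up to $2\pi$, so $\sum\alpha_j\ge\pi$. By Proposition \ref{qm}, (\ref{thr}) implies (\ref{NT}).

We turn to necessity. If $\sum\alpha_j>\pi$, then (\ref{NT}) fails for the bodies of Theorem \ref{T3}. If $\sum\alpha_j=\pi$, take a convex polygon of perimeter $L$ with vertices $p_j$ and exterior angles $2\alpha_j$. Outside it place small smooth convex bodies, with $\Gamma_j$ containing a piece of the exterior bisector around $p_j$. Let $1/h\in(2\pi/L){\bf N}$, and let $A\in C_0^\infty(\R)$ be even, nonzero and of small support.

Along each side, between the two flat pieces, take the wave $e^{it/h}A(\rho)$. Here $t$ is arclength along the polygon and $\rho$ is the transversal coordinate. The two waves meeting at $p_j$ are mirror images of each other. So their sum has zero normal derivative on $\Gamma_j$, and its trace is a constant times $e^{iq_js/h}A(s\sin\alpha_j)$. Extend the sum into $\cO_j$ as this trace times $\phi(y/\sqrt h)$, where $\phi\in C_0^\infty(\R)$ equals $1$ near $0$.

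The resulting function $u_h$ lies in $H^2_{comp}$, and its $L^2$ norm is bounded below. We have $Pu_h=O(h^2)$ outside $\cO$. Inside, $Pu_h$ is $O(h)$ and is supported in a set of area $O(h^{1/2})$. Thus $\|Pu_h\|=O(h^{5/4})$, and (\ref{NT}) fails.
\eproof

{\it Proof of Proposition \ref{vertex}.} Suppose the contrary, and choose
$$\sin\theta_1<\sigma_0<\sigma_1<q_j\sin\theta_3,\qquad\theta_*<\theta_3<\pi.$$
Orient $s$ along $\tau$. The directions $v(\theta)$ with $\theta_3\le|\theta|\le\pi$ point strictly into $\cO_j$ and do not belong to ${\cal C}$. So there is $t_0>0$ such that $x+t_0v(\theta)\in\cO_j\setminus\Sigma$ for all these directions and all $x\in\cO_j$ near $x_0$. If $x$ is near $x_0$, $|\xi|=q_j$ and $|\sigma|<\sigma_1$, then one of $\pm\xi/q_j$ is such a direction. By the invariance of $\mu$ over $\cO_j$, the hypothesis of Lemma \ref{trans} holds. Therefore
\begin{equation}\label{big}
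|\sigma|>\sigma_0\quad\mbox{$\mu$-a.e. over a neighborhood $U$ of $x_0$}.
\end{equation}

Choose $\theta_0$ with $\theta_1<\theta_0<\min(\arcsin\sigma_0,\pi-\theta_2)$, and put
$$\ell(x)=(x-x_0)\cdot(\cos\theta_0\,\tau+\sin\theta_0\,\nu(x_0)).$$
Since $\ell(x_0+v(\theta))=\sin(\theta+\theta_0)$, we have $\ell(x)\ge c|x-x_0|$ on $\Sigma$, with $c>0$. At $x_0$, for $|\xi|\le 1$ and $|\sigma|\ge\sigma_0$,
$$({\rm sgn}\,\sigma)\,\xi\cdot\nabla\ell\ge\sigma_0\cos\theta_0-(1-\sigma_0^2)^{1/2}\sin\theta_0>0.$$
Now $|\xi|\le 1$ $\mu$-a.e. off $\Gamma$, while $\eta=0$ $\mu$-a.e. over $\Gamma$ by Lemma \ref{force}. After shrinking $U$ we thus have
\begin{equation}\label{pos}
({\rm sgn}\,\sigma)\,\xi\cdot\nabla\ell>0\quad\mbox{$\mu$-a.e. over $U$}.
\end{equation}

Let $b$ be smooth and equal to ${\rm sgn}\,\sigma$ for $|\sigma|\ge\sigma_0/2$. Let $\varphi\in C_0^\infty(U)$ be real and equal to $1$ near $x_0$. Take $\delta>0$ so small that $\varphi=1$ near $\Sigma\cap\{\ell\le\delta\}$. Let $\phi$ be smooth, with $\phi'<0$ on $(-\infty,\delta)$ and $\phi=0$ on $[\delta,+\infty)$. The bounded operator $Q=\phi(\ell)\varphi\,b(hD_s)\varphi$ preserves $H^2$ and commutes with $q$. Hence
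$$h^{-1}\langle[h^2\Delta,Q]u_h,u_h\rangle=h^{-1}\left(\langle Qu_h,Pu_h\rangle-\langle QPu_h,u_h\rangle\right)\to 0.$$
This says that the derivative of $\phi(\ell)\varphi^2b(\sigma)$ along $\xi\cdot\partial_x$ has zero integral with respect to $\mu$. The term with a derivative of $\varphi$ vanishes over $\Sigma$, and the term with $b'$ vanishes a.e. by (\ref{big}). What remains is
$$\int\phi'(\ell)\,\varphi^2\,({\rm sgn}\,\sigma)\,\xi\cdot\nabla\ell\,d\mu=0.$$
By (\ref{pos}), $\mu$ vanishes over a neighborhood of $x_0$. This contradicts $x_0\in\Sigma$.
\eproof

\section{Proof of Theorem \ref{T3}}

Consider an oriented segment or half-line $x_0+t\omega$, $|\omega|=1$, which meets $\Gamma$ exactly at its endpoints, and transversally. The fronts of a pencil of rays around it have curvature
\begin{equation}\label{M}
M(t)=\frac{M(0)}{1+tM(0)},
\end{equation}
counted as positive for a diverging pencil. A {\it beam} is such a segment or half-line together with a function (\ref{M}) for which $\im M>0$.

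Let $y$ be the coordinate transversal to the beam, and $q$ the index along it. At an endpoint $x$, let $\tau$, $\kappa$ and $s$ denote the positively oriented unit tangent, the curvature and the arclength from $x$ on $\Gamma$. The restriction of the phase $q(t+M(t)y^2/2)$ to $\Gamma$ is ${\rm const}+\sigma s+\Theta s^2/2+O(s^3)$, where
\begin{equation}\label{J}
\sigma=q\,\omega\cdot\tau,\qquad\Theta=q\left(M(\omega\cdot\nu)^2-\kappa\,\omega\cdot\nu\right).
\end{equation}
We say that the beam begins, or ends, at the {\it junction} $(x,\sigma,\Theta)$. Reflection and refraction of pencils preserve $\sigma$ and $\Theta$. The number $M$ is the slope of a tangent line to the space of rays, and (\ref{M}), (\ref{J}) describe the action of the linearized ray maps on real or complex lines. The {\it reverse} of a bounded beam is given by $(-\omega,-\overline M)$. Its junctions are $(x,-\sigma,-\overline\Theta)$.

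A {\it resonator} of length $L$ is a finite collection of beams of the following kind.

\begin{itemize}
\item[(a)] The {\it trunk} is a chain of exterior beams, with distinct segments and total length $L$, from $B_2\in\Gamma_2$ to $B_1\in\Gamma_1$. Each begins at the junction where the preceding one ends. All these intermediate reflections are total: $|\sigma|>q_j$ on $\Gamma_j$.
\item[(b)] For $j=1,2$, the trunk or its reverse ends at a junction $(B_j,\sigma,\Theta)$ with $0<|\sigma|\le q_j/2$. Two beams in $\cO_j$, the {\it arms}, begin at $(B_j,\sigma,\Theta)$ and at $(B_j,-\sigma,-\overline\Theta)$. At its far end each arm satisfies
\begin{equation}\label{mir}
\omega=\nu,\qquad\re M=\kappa.
\end{equation}
\item[(c)] The reverses of the trunk and of the arms belong to the collection.
\item[(d)] Six exterior half-lines, the {\it leads}, begin at the two junctions $(B_j,\sigma,\Theta)$ and at the four junctions where the arms end.
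\end{itemize}

By (\ref{mir}), an arm ends at the junction where its reverse begins. So at every junction of a resonator exactly one beam begins on each side of $\Gamma$, except that there is no interior beam at a total reflection. The theorem is a consequence of the next two propositions.

\begin{prop}\label{geo} If $\sum\alpha_j>\pi$, there are strictly convex bodies, satisfying the no-eclipse condition, which have resonators of arbitrarily large length.
\end{prop}

\begin{prop}\label{ana} If there are resonators of arbitrarily large length, then (\ref{ST}) fails.
\end{prop}

{\it Proof of Proposition \ref{geo}.} {\it Step 1: a totally reflected periodic ray.} Choose $\gamma_j\in(0,\alpha_j)$ with $\sum\gamma_j=\pi$, and a convex polygon with consecutive vertices $p_j$, $j\in{\bf Z}/N{\bf Z}$, and exterior angles $2\gamma_j$. Let $\nu_j$ be the unit vector along the interior bisector at $p_j$. Let $D_j$ be the disc of radius $\varepsilon$ and center $p_j-\varepsilon\nu_j$. For small $\varepsilon$ these discs satisfy the no-eclipse condition, and the polygon is a periodic ray of the exterior billiard.

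We use three standard facts about such billiards (see \cite{I2}, \cite{Mor}). A ray trapped in both time directions is determined by the sequence of discs it visits. Periodic rays are hyperbolic. Their unstable manifolds are smooth diverging pencils.

A ray going from $D_{j-1}$ to $D_j$ and then to $D_{j+1}$ is reflected at a point with normal $\nu_j+O(\varepsilon)$. This point lies in an arc $I_j$ of length $O(\varepsilon^2)$ around $p_j$, and there $|\sigma|=\cos\gamma_j+O(\varepsilon)>q_j$.

Let $\omega_0$ be the direction from $p_N$ to $p_1$. Fix a small $\vartheta>0$; afterwards $\varepsilon$ is taken small depending on $\vartheta$. Let $B\in\partial D_1$ be a point whose normal makes the angle $\vartheta$ with $-\omega_0$. Minimize the length of broken lines that start at $B$ and visit $k$ closed discs in the cyclic order $D_N,D_{N-1},...$. By the no-eclipse condition the minimizers are billiard rays. Letting $k\to\infty$ along a subsequence and reversing, we get a ray ending at $B$ whose past has the itinerary of the polygon. By the first fact, its backward limit set is the polygon. So it belongs to the unstable pencil. Its angle of incidence at $B$ is $\vartheta+O(\varepsilon)$, whence $0<|\sigma|<q_1/2$.

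{\it Step 2: reshaping two discs.} Near $B$ the unstable pencil has real data $(\sigma,\Theta)$ and curvature $M>0$. Consider the two pencils leaving $\partial D_1$ inwards, in a medium of index $q_1$, with data $\pm(\sigma,\Theta)$. Let $\omega_\pm$ and $M_\pm$ be their directions and curvatures at $B$. Put
\begin{equation}\label{eta}
\eta_+=(1-\sigma^2)^{1/2},\qquad\eta_-=(q_j^2-\sigma^2)^{1/2},
\end{equation}
here with $j=1$. Then (\ref{J}) gives
$$q_1^{-1}\eta_-^2M_\pm+\eta_-/\varepsilon=\pm\left(\eta_+^2M+\eta_+/\varepsilon\right).$$
Since $\eta_+>\eta_-$ and $\eta_-\le q_1$, we get $M_+>0$ and $M_-<-1/\varepsilon$. By (\ref{M}), both pencils are regular and diverging at the points $A_\pm=B+2\varepsilon\omega_\pm$. Their fronts through $A_\pm$ are therefore smooth arcs of positive curvature with outer normals $\omega_\pm$. We call these arcs the mirrors.

Consider four arcs: $I_1$, a short arc of $\partial D_1$ at $B$, and short pieces of the two mirrors. Each lies strictly on the inner side of every tangent to the other three. For the pair of mirrors this follows from
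$$(A_\mp-A_\pm)\cdot\omega_\pm=2\varepsilon(\omega_+\cdot\omega_--1)<0.$$
For the other pairs, rescale $D_1$ to the unit disc. As $\vartheta,\varepsilon\to 0$, the arc $I_1$ and the points $B$, $A_\pm$, with their normals, tend to the three distinct points of the circle with normals $\nu_1,-\omega_0,\omega_0$. For these the inequalities are strict.

We can thus join the four arcs into a smooth closed curve of positive curvature and diameter $O(\varepsilon)$. Let $\cO_1$ be its interior. Construct $\cO_2$ from $D_2$ in the same way, using the reversed polygon, and put $\cO_j=D_j$ for $j\ge 3$. The no-eclipse condition holds for small $\varepsilon$.

The half-lines $A_\pm+t\omega_\pm$ have directions $\omega_0+O(\vartheta)$. The ray reflected at $B$ makes the angle $2\vartheta+O(\varepsilon)$ with $-\omega_0$. The directions from $p_1$ to the other vertices form a finite set which does not contain $\omega_0$. So for small $\vartheta$, and then small $\varepsilon$, these three half-lines and all nearby ones miss the other bodies. The same is true at $\cO_2$. We now fix $\vartheta$ and $\varepsilon$.

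{\it Step 3: long trunks.} Let $F$ be the return map of the billiard after two turns around the polygon. It is analytic and area preserving, with a hyperbolic fixed point whose eigenvalues are positive. By Moser's normal form \cite{Mo}, there are local coordinates in which
$$F(X,\Xi)=\left(X\Lambda(X\Xi),\,\Xi/\Lambda(X\Xi)\right),\qquad\Lambda_0:=\Lambda(0)>1,$$
with $\Lambda$ analytic. The ray ending at $B$ passes through a point $(a,0)$ close to the origin. The reverse of the corresponding ray for $\cO_2$ passes through a point $(0,b)$ close to the origin.

Put $a_k=a+1/k$, $b_k=b+1/k$ and $\rho_k=(a_k\Lambda_0^{-k},b_k)$. The product $X\Xi$ is invariant and is $O(\Lambda_0^{-k})$ at $\rho_k$. Direct differentiation then gives
\begin{equation}\label{nf}
F^k(\rho_k)=(a_k,0)+O(k\Lambda_0^{-k}),\qquad DF^k(\rho_k)(\pm i\Lambda_0^{-k},1)=(\pm i,0)+O(k\Lambda_0^{-k}).
\end{equation}
Extend the ray from $\rho_k$ to $F^k(\rho_k)$ by a fixed number of reflections at each end, until it reaches the short arcs at $B$ and at its counterpart on $\Gamma_2$. Equip it with the function $M$ defined by the complex line through $(\pm i\Lambda_0^{-k},1)$, the sign being chosen so that $\im M>0$. For large $k$ this is a trunk, and its length tends to infinity. Its segments are distinct, since it follows the itinerary of the polygon and is not the polygon.

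{\it Step 4: adjusting the mirrors.} Define the arms by (b). By (\ref{nf}), at its end on $\Gamma_1$ the $k$-th trunk differs by $O(e^{-ck})$, $c>0$, from the ray with parameter $a_k$ in the unstable pencil. This applies to position, direction and $M$. The same holds at $\Gamma_2$, with $b_k$. Hence each arm hits its mirror at a point $s_k$ where (\ref{mir}) holds up to $O(e^{-ck})$.

Up to an error of the same size, $s_k$ is the image of $a_k$ or $b_k$ under a fixed diffeomorphism. So the intervals $|s-s_k|\le k^{-3}$, $k\ge k_0$, are disjoint. Displace each mirror along its normal by
$$\sum_{k\ge k_0}\left(\beta_k(s-s_k)+\beta_k'(s-s_k)^2\right)\phi(k^3(s-s_k)),$$
where $\phi\in C_0^\infty(-1,1)$ equals $1$ near $0$. The points $s_k$ do not move, and we can choose $\beta_k,\beta_k'=O(e^{-ck})$ so that (\ref{mir}) holds exactly. The series converges in $C^\infty$, and the curvature stays positive if $k_0$ is large. The trunks are unaffected, and the leads escape by Step 2. We have obtained a resonator for every $k\ge k_0$.
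\eproof

{\it Proof of Proposition \ref{ana}.} Fix a resonator. Let $\lambda=h^{-1}+z$, with $z$ in a bounded set.

{\it Step 1: asymptotic solutions.} To each junction, each side of $\Gamma$ and each polynomial $U$ we attach a wave, depending linearly on $U$. If a beam begins there, we take
$$e^{i\lambda qt+iqM(t)Y^2/2}\sum_{l\ge 0}h^lp_l(t,Y),\qquad Y=y/\sqrt h,$$
with $p_l$ polynomial in $Y$. Since $M'=-M^2$, the Helmholtz equation becomes
$$2iq\left(\partial_t+MY\partial_Y+M/2\right)p_l+\partial_Y^2p_l=g_l,$$
where $g_0=0$ and $g_l$ is a polynomial determined by $p_{l-1}$ and $z$. This is a triangular system of linear differential equations for the coefficients. We take $p_l(0,\cdot)=0$ for $l\ge 1$. For $p_0(0,\cdot)$ we take the rescaling of $U$ which makes $U(s/\sqrt h)$ the leading amplitude on $\Gamma$. The degree of $p_0(t,\cdot)$ is that of $U$, and for constant $U$
\begin{equation}\label{p0}
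p_0=U(1+tM(0))^{-1/2}.
\end{equation}

On the inner side of a total reflection we use normal coordinates, with $S=s/\sqrt h$ and $T=y/h\le 0$. We take $\eta_-=i|\eta_-|$ in (\ref{eta}) and the boundary layer
$$e^{i\sigma s/h+i\Theta S^2/2+|\eta_-|T}\sum_{l\ge 0}h^{l/2}p_l(S,T),\qquad p_0=U(S).$$
For $l\ge 1$ the equation prescribes $(\partial_T^2+2|\eta_-|\partial_T)p_l$ as a polynomial determined by the preceding terms. It has a unique polynomial solution with $p_l(S,0)=0$.

Each wave is restricted to its own medium and cut off outside a small fixed neighborhood of its axis, or of its base point for a boundary layer. These cutoffs produce errors $O(h^\infty)$.

By Taylor's formula, the Cauchy data $(w,-ih\partial_\nu w)$ of a wave at a junction are $e^{i\sigma s/h+i\Theta S^2/2}$ times a series in $h^{1/2}$ with coefficients polynomial in $S$. The remainders are controlled by $\im\Theta>0$. Let the sign $+$ refer to the exterior and $-$ to the interior. Where the wave begins, the leading coefficient is $(U,\pm\eta_\pm U)$. Where a beam of length $\ell$ ends, it is $(V,\mp\eta_\pm V)$ with $\deg V\le\deg U$. All coefficients at that end contain the factor $e^{iq\ell/h}e^{izq\ell}$. Let $\zeta$ be the vector of the numbers $e^{iq\ell/h}$, one for each bounded beam.

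Let ${\bf U}$ be the list of the polynomials $U_\pm$, two for each junction. The jumps across $\Gamma$ of the Cauchy data of the sum of all waves are also described by two series for each junction. We write them as
$$\sum_{l\ge 0}h^{l/2}\cT_l(z,\zeta){\bf U}.$$
On polynomials of bounded degree, each $\cT_l$ is a finite matrix, entire in $z$ and affine in $\zeta$. At a given junction,
\begin{equation}\label{T0}
\cT_0{\bf U}=\big(U_+-U_-+V_+-V_-,\ \ \eta_+(U_+-V_+)+\eta_-(U_--V_-)\big),
\end{equation}
where $V_\pm=0$ if no beam arrives from that side. Thus $\cT_0$ preserves the space of lists of degree at most $d$. Let $\Delta_d(z)$ be its determinant on this space for $\zeta={\bf 1}=(1,...,1)$. The terms $V_\pm$ tend to $0$ as $\im z\to+\infty$, and $\eta_++\eta_-\neq 0$. Therefore $\Delta_d\not\equiv 0$ for every $d$.

{\it Step 2: $\Delta_0$ has a zero $z_0=O(1/L)$.} For constant polynomials, the vanishing of (\ref{T0}) means
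$$U_+=rV_++(1-r)V_-,\qquad U_-=(1+r)V_+-rV_-,\qquad r=\frac{\eta_+-\eta_-}{\eta_++\eta_-}.$$
At a total reflection $|r|=1$. At the other junctions $|\sigma|\le q_j/2$, so $r$ stays in a compact subset of $(0,1)$. The factors in (\ref{p0}) for a beam of length $\ell$ and for its reverse have a product of modulus $1$, since $(1-\ell M(\ell))(1+\ell M(0))=1$.

It follows that an amplitude sent into an arm of length $\ell$ in $\cO_j$ returns multiplied by
$$E(z)=c\,\frac{1-q_j}{1+q_j}\,e^{2izq_j\ell},\qquad|c|=1.$$
Let $E,E'$ be these factors for the two arms at $B_j$, in the order of (b). Let $V$ be the amplitude arriving along the trunk. The amplitudes $W,W'$ sent into the arms satisfy
$$W=(1+r)V-rE'W',\qquad W'=-rEW.$$
The amplitude sent back along the trunk is $(1-r)EW=\varrho_j(z)V$, where
$$\varrho_j=\frac{(1-r^2)E}{1-r^2EE'}.$$
The leads and boundary layers impose no further condition. Hence $\Delta_0(z)=0$ whenever
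\begin{equation}\label{quant}
c_0\,e^{2izL}\varrho_1(z)\varrho_2(z)=1,
\end{equation}
where $c_0$ is a constant of modulus $1$.

On a disc around $0$, the functions $|\varrho_j|$ are bounded above and below. Both the disc and the bounds are independent of the resonator. On a smaller fixed disc we can therefore write $c_0\varrho_1\varrho_2=e^{G}$, with $G$ analytic and $|G|\le C_0$ uniformly. For large $L$, Rouch\'e's theorem gives a zero $z_0$ of $2izL+G(z)$ with $|z_0|<C_0/L$. It solves (\ref{quant}).

{\it Step 3: the contradiction.} Assume (\ref{ST}), and fix a resonator so long that $|z_0|<C_1/2$. By simultaneous Diophantine approximation, there is a sequence $h\to 0$ along which $\zeta\to{\bf 1}$. We work along this sequence.

On lists of constants, $\cT_0(z,{\bf 1})^{-1}$ has a pole at $z_0$, of order $k+1$, say. Choose a list of constants ${\bf F}$ with
$${\bf U}_*:=\lim_{z\to z_0}(z-z_0)^{k+1}\cT_0(z,{\bf 1})^{-1}{\bf F}\neq 0.$$
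Then $\cT_0(z_0,{\bf 1}){\bf U}_*=0$. By (\ref{T0}), ${\bf U}_*$ has a nonzero entry on some bounded beam.

Fix a large integer $J$ and consider the equations
\begin{equation}\label{rec}
\cT_0{\bf U}_0={\bf F},\qquad\cT_0{\bf U}_l=-\sum_{i=1}^l\cT_i{\bf U}_{l-i},\quad 1\le l\le J.
\end{equation}
They involve only polynomials of degree at most some $d=d(J)$. Choose a closed disc $D$ centered at $z_0$, of radius less than $C_1/2$, containing no other zero of $\Delta_d$. For small $h$, (\ref{rec}) has a solution for $z\in\partial D$, bounded uniformly in $z$ and $h$.

Let $w(z)$ be the sum of the waves attached to $\sum_{l\le J}h^{l/2}{\bf U}_l$, with all series truncated at $l=J$. Fix a ball ${\cal B}\Supset\cO$, and cut off the leads so far away that $\omega\cdot(x'-x)\ge 1$ for $x\in{\cal B}$ and $x'$ in the cutoff region. Let $f_\infty$ be the error created by these last cutoffs. The kernel of $R_0(\lambda)$ is $e^{i\lambda|x-x'|}$ times a symbol, and the phase $|x-x'|+\omega\cdot x'$ has derivative at least $1$ along $\omega$. Integration by parts in this direction gives $R_0(\lambda)f_\infty=O(h^\infty)$ on ${\cal B}$. By (\ref{res}) and (\ref{ST}), the same is true of $R(\lambda)f_\infty$.

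Below, $C$ is independent of $J$. Away from $\Gamma$ we have $(\Delta+\lambda^2q^2)w=f_\infty+O(h^{J/2-C})$ in $L^2$. The jumps of the Cauchy data of $w$ are the Gaussians prescribed by ${\bf F}$, up to $O(h^{J/2-C})$ in $H^2(\Gamma)$. These Gaussians do not depend on $z$. Choose $v_h\in H^2(\cO)$, independent of $z$, whose extension by zero has exactly these jumps.

After a correction of size $O(h^{J/2-C})$ in $H^2(\cO)$, the function $w-v_h$ belongs to $H^2_{comp}(\R^2)$. Now (\ref{left}) and (\ref{ST}) give, in $L^2({\cal B})$ and for $z\in\partial D$,
$$w(z)=v_h-R(\lambda)\left(1_\cO(\Delta+\lambda^2q^2)(v_h|_\cO)\right)+O(h^{J/2-C-|p|}).$$
The first two terms on the right are analytic in $z$ on $D$. For $J$ large enough we conclude that
\begin{equation}\label{cont}
\left\|\frac{1}{2\pi i}\int_{\partial D}(z-z_0)^kw(z)\,dz\right\|_{L^2({\cal B})}=O(h).
\end{equation}

On the other hand, ${\bf U}_0\to\cT_0(z,{\bf 1})^{-1}{\bf F}$ uniformly on $\partial D$. By the residue theorem, the function in (\ref{cont}) is the sum of the leading terms of the waves attached to ${\bf U}_*$ at $z=z_0$, up to $o(h^{1/4})$ in $L^2$. Take a bounded beam on which ${\bf U}_*$ is nonzero, and an interior point of its segment lying on no other segment or lead. Near that point only this beam and its reverse contribute. They oscillate in opposite directions, so they are asymptotically orthogonal. The norm in (\ref{cont}) is therefore at least $ch^{1/4}$ with $c>0$, a contradiction.
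\eproof

\section{Proof of Corollary \ref{C}}

We use only (\ref{NT}), which holds by Theorems \ref{T1} and \ref{T2}. By the semigroup argument recalled in \cite[Section 2]{CV}, exponential decay follows from the estimate
\begin{equation}\label{int}
\|u\|_{L^2(\Omega)}\le Ch^{-1}\|(h^2\Delta+\widetilde q^{\,2})u\|_{L^2(\Omega)},\quad 0<h\ll 1,
\end{equation}
for $u\in H^2(\Omega)$ with $h\partial_\nu u=iau$ on $\partial\Omega$.

If (\ref{int}) fails, there is a sequence of such functions with $\|u_h\|=1$ and $(h^2\Delta+\widetilde q^{\,2})u_h=o(h)$. By Green's formula, $h\nabla u_h$ is bounded in $L^2(\Omega)$, while $u_h$ and $h\partial_\nu u_h$ tend to $0$ in $L^2(\partial\Omega)$. For a field $Z$ vanishing near the interfaces, the computation that gave (\ref{rel}) now gives
$$2\re\int_\Omega(DZ\,h\nabla u_h)\cdot h\nabla\overline u_h+\int_{\partial\Omega}Z\cdot\nu\,|h\nabla u_h|^2=2\re\int_{\partial\Omega}h\partial_\nu u_h\,Z\cdot h\nabla\overline u_h+o(1).$$
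Take $Z$ as in (\ref{cap}), with $x_0\in\partial\Omega$, $\delta$ small and $\omega'$ close to $\nu(x_0)$. By convexity, $Z$ vanishes near the interfaces and $Z\cdot\nu\ge|Z|/2$ on $\partial\Omega$. So the integral on the right can be absorbed, up to $o(1)$. Varying $\omega'$ and $x_0$, we find that $h\nabla u_h\to 0$ in $L^2$ near $\partial\Omega$. Green's formula with a cutoff then gives $u_h\to 0$ there.

A cutoff of $u_h$ is thus a quasimode for the index $\widetilde q$, with $\Sigma\subset\Omega_{m+1}$. Lemmas \ref{force} and \ref{face} remain valid when $\partial\Omega_1,...,\partial\Omega_m$ are added to $\Gamma$. Indeed, their proofs use only that the index jumps upwards in the direction $\nu$.

Suppose that $\Sigma\subset\Omega_{k+1}$ but $\Sigma\not\subset\Omega_k$, where $1\le k\le m$. By convexity there is a unit vector $\omega$ with $\max_\Sigma\omega\cdot x\ge\max_{\overline\Omega_k}\omega\cdot x$. A maximum point of $\omega\cdot x$ on $\Sigma$ which lies on an interface must then lie on $\partial\Omega_k$ and have $\nu=\omega$. This contradicts Lemma \ref{face}. By induction $\Sigma\subset\Omega_1$. A second cutoff now produces a quasimode for $q$, which is impossible by Proposition \ref{qm}.
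\eproof

\begin{thebibliography}{99}

\bibitem{B} N. Burq, Semi-classical estimates for the resolvent in nontrapping geometries, Int. Math. Res. Not. 2002, no. 5, 221--241.

\bibitem{BC} N. Burq and H. Christianson, Imperfect geometric control and overdamping for the damped wave equation, Comm. Math. Phys. 336 (2015), 101--130.

\bibitem{CPV} F. Cardoso, G. Popov and G. Vodev, Distribution of resonances and local energy decay in the transmission problem II, Math. Res. Lett. 6 (1999), 377--396.

\bibitem{CV} F. Cardoso and G. Vodev, Boundary stabilization of transmission problems, J. Math. Phys. 51 (2010); arXiv:0910.3778.

\bibitem{CSGS} S. N. Chandler-Wilde, E. A. Spence, A. Gibbs and V. P. Smyshlyaev, High-frequency bounds for the Helmholtz equation under parabolic trapping and applications in numerical analysis, arXiv:1708.08415.

\bibitem{EIMO} S. Ervedoza, A. Imba, A. Mercado and A. Osses, Observability of wave and plate equations with rough coefficients and interfaces: a multiplier approach, arXiv:2608.00912.

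\bibitem{Ga} L. Gagnon, Sufficient conditions for the controllability of wave equations with a transmission condition at the interface, arXiv:1711.00448.

\bibitem{Gal} J. Galkowski, The quantum Sabine law for resonances in transmission problems, Pure Appl. Anal. 1 (2019), 27--100.

\bibitem{G} C. G\'erard, Asymptotique des p\^oles de la matrice de scattering pour deux obstacles strictement convexes, M\'em. Soc. Math. France 31 (1988).

\bibitem{GPS} I. G. Graham, O. R. Pembery and E. A. Spence, The Helmholtz equation in heterogeneous media: a priori bounds, well-posedness, and resonances, arXiv:1801.08095.

\bibitem{I1} M. Ikawa, Decay of solutions of the wave equation in the exterior of two convex obstacles, Osaka J. Math. 19 (1982), 459--509.

\bibitem{I2} M. Ikawa, Decay of solutions of the wave equation in the exterior of several convex bodies, Ann. Inst. Fourier 38 (1988), 113--146.

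\bibitem{La} D. Lafontaine, Scattering for NLS with a sum of two repulsive potentials, arXiv:1812.04968.

\bibitem{MZ} F. Maci\`a and E. Zuazua, On the lack of observability for wave equations: a Gaussian beam approach, Asymptot. Anal. 32 (2002), 1--26.

\bibitem{Mi} L. Miller, Refraction of high-frequency waves density by sharp interfaces and semiclassical measures at the boundary, J. Math. Pures Appl. 79 (2000), 227--269.

\bibitem{MS} A. Moiola and E. A. Spence, Acoustic transmission problems: wavenumber-explicit bounds and resonance-free regions, Math. Models Methods Appl. Sci. 29 (2019), 317--354.

\bibitem{Mor} T. Morita, The symbolic representation of billiards without boundary condition, Trans. Amer. Math. Soc. 325 (1991), 819--828.

\bibitem{Mo} J. Moser, The analytic invariants of an area-preserving mapping near a hyperbolic fixed point, Comm. Pure Appl. Math. 9 (1956), 673--692.

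\bibitem{PV} G. Popov and G. Vodev, Resonances near the real axis for transparent obstacles, Comm. Math. Phys. 207 (1999), 411--438.

\bibitem{R} J. Ralston, Gaussian beams and the propagation of singularities, in: Studies in Partial Differential Equations, MAA Stud. Math. 23 (1982), 206--248.

\bibitem{Va} L. Vacossin, Resolvent estimates in strips for obstacle scattering in 2D and local energy decay for the wave equation, arXiv:2211.17003.

\bibitem{V} G. Vodev, On the uniform decay of the local energy, Serdica Math. J. 25 (1999), 191--206.

\bibitem{Z} M. Zworski, Semiclassical Analysis, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
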